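\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\dv}{\operatorname{dv}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ra}{\rightarrow}

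\begin{document}
\title{Codimension-one collapse and constituent monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limit of the Yang--Mills functional on a circle bundle as the fibres shrink, over a base of any dimension $n\geq 3$ and for any compact simply connected simple structure group. A sequence of connections of bounded energy determines a constant holonomy and a collection of integral cycles of codimension $3$ in the base, labelled by nodes of the extended Dynkin diagram. The energy $\Gamma$--converges to a weighted sum of the volumes of these cycles. The weights are the masses of the constituent monopoles of a caloron. For instantons, in dimension $4$ or on manifolds with special holonomy, the cycles are calibrated and carry all the energy. The proof rests on a sharp refinement of the Bogomolny bound.
\end{abstract}
\maketitle

\section{Introduction}

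This paper describes what becomes of instantons when a manifold collapses along a circle. We consider a circle bundle $\pi\colon M\ra X$ over a Riemannian manifold of dimension $n\geq 3$, with metrics $g_\epsilon=g+\epsilon^2\theta^2$, and let $\epsilon\ra 0$. The basic example is $\R^3\times S^1$, whose instantons are called \emph{calorons}. Foscolo--Ross \cite{FR} constructed calorons with arbitrary structure group by gluing together widely separated constituent monopoles. They expected such configurations to reflect the general behaviour of collapsing instantons, and suggested that they should also model curvature concentration on collapsing manifolds with special holonomy. We prove a decomposition into constituents in all dimensions. It applies to every sequence of connections of bounded energy, whether or not they solve an equation.

Let $G$ be a compact simply connected simple Lie group. Its conjugacy classes form a simplex, the fundamental alcove $A^+$, which has one wall for each node $\mu=0,\dots,\rk$ of the extended Dynkin diagram. A point $\omega\in A^+$ has affine coordinates $\omega_\mu\geq 0$ with $\sum m_\mu\omega_\mu=1$, where the $m_\mu$ are the dual Coxeter labels. We normalise the Yang--Mills energy $\YM$ so that the basic instanton on $\R^4$ has energy $1$. Then $\omega_\mu$ is the energy of a constituent of type $\mu$ in a caloron with holonomy $\omega$. Our first result, proved in Theorems \ref{thm:Compactness} and \ref{thm:Recovery}, identifies the $\Gamma$--limit of the energy.

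\begin{theorem*}
Let $\epsilon_i\ra 0$ and let $\A_i$ be $G$--connections on $(M,g_{\epsilon_i})$ with bounded energy. Along a subsequence, the holonomy round the fibres converges to a constant $\omega\in A^+$, and the connections determine integral $(n-3)$--cycles $Q_\mu$ in $X$, one for each $\mu$ with $\omega_\mu>0$. Their masses satisfy
\[
\liminf_{i\ra\infty}\YM_{\epsilon_i}(\A_i)\geq \sum_\mu \omega_\mu\,\Mass(Q_\mu).
\]
If $X$ is closed and the connections live on a fixed bundle $P$, then $Q_\mu$ is Poincar\'e dual over $\R$ to $m_\mu\,\pi_\ast c_2(P)$. If moreover $H^3(X;\Z)$ is torsion-free, then every $\omega$ and every choice of integral cycles in these classes arises from a sequence for which equality holds.
\end{theorem*}

We call the $Q_\mu$ the \emph{constituents} of the sequence. No genericity is assumed of $\omega$. For instantons the inequality becomes an identity. The following is a special case of Theorem \ref{thm:Instantons}, which also allows boundaries and more general collapsing metrics.

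\begin{theorem*}
Suppose that $X$ is closed and that the $\A_i$ live on a fixed bundle and are of one of the following kinds:
\begin{enumerate}
\item anti-self-dual connections on a circle bundle over a $3$--manifold $X$;
\item $G_2$--instantons on $X\times S^1$, where $X$ is a Calabi--Yau $3$--fold;
\item $\mathrm{Spin}(7)$--instantons on $X\times S^1$, where $X$ is a $G_2$--manifold.
\end{enumerate}
Then, along a subsequence, the constituents are respectively effective $0$--cycles, special Lagrangian cycles or coassociative cycles, and the energy densities converge to the measure $\sum_\mu\omega_\mu\|Q_\mu\|$.
\end{theorem*}

Thus on a collapsing $4$--manifold an instanton of charge $k$ splits into $km_\mu$ points of energy $\omega_\mu$ for each $\mu$ with $\omega_\mu>0$. When $\omega$ lies in the interior of the alcove, we also show that the rescaled holonomy converges to the Higgs field of the Dirac monopole with these sources (Proposition \ref{prop:Dirac}). Both features of the solutions of \cite{FR} are therefore universal. In dimension $4$ there is a purely local version, Theorem \ref{thm:Local}.

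The weights $\omega_\mu$ come from an inequality on $\R^3\times S^1$. A connection with holonomy $\omega$ at infinity has integer charges $n_0,\dots,n_\rk$, and the Bogomolny bound \cite{Bogomolny} gives $\YM\geq|\sum\omega_\mu n_\mu|$. This is too weak for our purposes, since constituents of different types and opposite signs cancel in it. Theorem \ref{thm:Bogomolny} says that they cannot cancel in the energy.

\begin{theorem*}
Among connections on $\R^3\times S^1$ with holonomy $\omega$ in the interior of $A^+$ and charges $n_0,\dots,n_\rk$, the infimum of $\YM$ is $\sum_\mu\omega_\mu|n_\mu|$.
\end{theorem*}

In particular calorons exist only if all $n_\mu\geq 0$, as conjectured in \cite[\S 6]{FR}. To prove the inequality we modify the Chern--Weil form by a map of the Cartan subalgebra that is equivariant for the affine Weyl group. Kirszbraun's theorem provides such a map which has Lipschitz constant $1$ and reverses the signs of any chosen set of the $\omega_\mu$. The resulting closed $3$--forms also define the cycles $Q_\mu$.

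Constituent monopoles were discovered by Kraan--van Baal \cite{KvB} and Lee--Lu \cite{LL}, and described for general groups by Lee \cite{Lee}. We use the view of a caloron as a monopole for the loop group, due to Garland--Murray \cite{GM}. The idea of locating monopoles where the holonomy meets the walls of the alcove is familiar in physics, see \cite{FTW}. On a fixed manifold, Tian \cite{Tian} showed that instantons concentrate on calibrated cycles of codimension $4$. The multiplicities there are integers, whereas ours are fractional and vary continuously with $\omega$.

The closest earlier results concern $SU(2)$ monopoles of large mass, in the programme of Donaldson--Segal \cite{DS}. Parise--Pigati--Stern \cite{PPS} proved that the $SU(2)$ Yang--Mills--Higgs energy $\Gamma$--converges to area in codimension $3$. Li \cite{Li} obtained calibrated cycles and an energy identity for $G_2$ and Calabi--Yau monopoles; see also Fadel--Oliveira \cite{FO}. In our language these works treat $S^1$--invariant $SU(2)$ connections, for which a single type of constituent occurs. The overall plan of extracting integral cycles from Jacobian-type forms is taken from \cite{PPS} and from Ginzburg--Landau theory \cite{ABO,JS}.

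Our converse is variational. It realises calibrated constituents by connections that solve the instanton equation up to an error tending to zero in $L^2$, and we do not claim that these can be corrected to exact solutions. We also do not analyse what happens near singular fibres of a collapse.

\subsubsection*{Plan of the paper} Section \ref{sec:Setup} sets up notation and shows that the holonomy becomes constant. Section \ref{sec:Forms} introduces the closed $3$--forms and proves the sharp bound on $\R^3\times S^1$. The constituents are constructed in Section \ref{sec:Compactness}, and connections with prescribed constituents in Section \ref{sec:Recovery}. Section \ref{sec:Instantons} treats instantons.

\section{Circle bundles and holonomy}\label{sec:Setup}

We first fix our conventions. Constants $C$ never depend on $\epsilon$.

\subsubsection*{The base manifold} Let $(X,g)$ be a connected oriented Riemannian manifold of dimension $n\geq 3$. Let $\pi\colon M\ra X$ be a principal bundle with group $S^1=\R/2\pi\Z$ and connection form $\theta$. We put $g_\epsilon=g+\epsilon^2\theta^2$ and orient $M$ by $\theta\wedge\dv_g$. The mean over a fibre is written $\fint$, and $\pi_\ast(\theta\wedge\eta+\eta')=2\pi\fint\eta$ for horizontal forms $\eta,\eta'$.

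A $3$--form $J$ on $X$ is identified with the $(n-3)$--current $\eta\mapsto\int_XJ\wedge\eta$. An \emph{integral cycle} $Q$ is an integer rectifiable current without boundary and of locally finite mass \cite{Federer}. Its mass measure is $\|Q\|$ and its total mass is $\Mass(Q)$.

\subsubsection*{The structure group} Let $G$ be compact, simple and simply connected, with maximal torus $T$, Cartan subalgebra $\Lie{h}$ and Weyl group $W$. An element $x\in\Lie{h}$ acts on the root space $\Lie{g}_\alpha$ by $i\alpha(x)$, and the coroot lattice $\Lambda$ is the kernel of $x\mapsto e^{2\pi x}$. Let $\alpha_1,\dots,\alpha_\rk$ be the simple roots and $\alpha_0$ the lowest root. The invariant inner product is normalised by $|\alpha_0^\vee|^2=2$. The labels $m_\mu$ are defined by $m_0=1$ and $\sum m_\mu\alpha_\mu^\vee=0$.

On $\R\oplus\Lie{h}$, whose points we write as $(\ell,\xi)$, we use the linear coordinates
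\begin{equation}\label{eq:Coordinates}
\xi_\mu=\ell\,\delta_{\mu 0}+\langle\xi,\alpha_\mu^\vee\rangle,\qquad \mu=0,\dots,\rk .
\end{equation}
Then $\ell=\sum m_\mu\xi_\mu$. For $\omega\in\Lie{h}$ we write $\omega_\mu$ for the coordinates of $(1,\omega)$. The alcove is $A^+=\{\omega : \omega_\mu\geq 0\text{ for all }\mu\}$, with interior $\mathring{A}^+$. For $\omega\in A^+$ we set $I(\omega)=\{\mu:\omega_\mu>0\}$.

An element $w=(w',\lambda)$ of the affine Weyl group $\widehat{W}=W\ltimes\Lambda$ acts on $\Lie{h}$ \emph{at level $\ell$} by $w_\ell\,\xi=w'\xi+\ell\lambda$. We abbreviate $w_1$ to $w$. The alcove is a strict fundamental domain for the action at level $1$, and
\begin{equation}\label{eq:Dirichlet}
|a-wb|\geq|a-b|\qquad\text{for all }a,b\in A^+,\ w\in\widehat{W}.
\end{equation}
Indeed, if $a$ is an interior point, a point of $\widehat{W}b$ nearest to $a$ cannot be separated from $a$ by a wall of $A^+$, so it is $b$.

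\subsubsection*{Energy} Let $\A$ be a connection on a $G$--bundle $P\ra M$. Split its curvature as $F=F_X+E\wedge\theta$ with $F_X$ and $E$ horizontal. Then
\begin{equation}\label{eq:Energy}
\YM_\epsilon(\A)=\frac{1}{8\pi^2}\int_M|F|^2\dv_{g_\epsilon}=\int_Xe_\epsilon(\A)\dv_g,\qquad e_\epsilon(\A)=\frac{1}{4\pi}\fint\big(\epsilon|F_X|^2+\epsilon^{-1}|E|^2\big).
\end{equation}
The form $c_2(\A)=-\frac{1}{8\pi^2}\langle F\wedge F\rangle$ represents the class $c_2(P)$ given by the generator of $H^4(BG;\Z)$. Its fibre integral is $\pi_\ast c_2(\A)=\frac{1}{2\pi}\fint\langle E\wedge F_X\rangle$.

We call a sequence of metrics $g_i$ on $M$ \emph{collapsing} if $g_i/g_{\epsilon_i}\ra 1$ locally uniformly for some $\epsilon_i\ra 0$. The ratio of the two energy densities then tends to $1$, so the results of Sections \ref{sec:Compactness} and \ref{sec:Recovery} hold for such metrics as well.

\subsubsection*{Holonomy} Over a ball in $X$ both $M$ and $P$ are trivial, and we can write $\A=A+\Phi\,dt$. The \emph{Higgs field} $\Phi$ takes values in the loop algebra $L\Lie{g}$, regarded as the space of connections on the circle. We have
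\begin{equation}\label{eq:E}
E=d\Phi-\nabla_tA,\qquad \nabla_t=\partial_t+[\Phi,\,\cdot\,].
\end{equation}
Every connection on the circle is equivalent under the loop group $LG$ to a unique constant $h\in A^+$. This defines a map $h\colon X\ra A^+$. Let $U$ be the inverse of the holonomy round the fibres. It is a section over $M$ of the bundle of groups associated with $P$. It is parallel along the fibres and conjugate to $e^{2\pi h}$. Since $|d_\A U|\leq C\fint|E|$ and the quotient map $G\ra A^+$ is Lipschitz,
\begin{equation}\label{eq:dh}
|dh|\leq C\fint|E|.
\end{equation}

\begin{lemma}\label{lem:Holonomy}
Let $\epsilon_i\ra 0$ and suppose that $e_{\epsilon_i}(\A_i)$ is bounded in $L^1_{\rm loc}$. Along a subsequence, $h_i$ converges in $L^2_{\rm loc}$ to a constant $\omega\in A^+$. For each $r>0$, the part of a fixed compact set where $|h_i-\omega|\geq r$ has volume $O(\epsilon_i^{n/(n-2)})$.
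\end{lemma}
\begin{proof}
By \eqref{eq:Energy} and \eqref{eq:dh}, $\|dh_i\|_{L^2}=O(\epsilon_i^{1/2})$ on every compact connected smooth domain. The Sobolev--Poincar\'e inequality bounds the distance of $h_i$ from its mean in $L^{2n/(n-2)}$ by the same quantity. The means converge along a subsequence, and Chebyshev's inequality gives the last claim.
\end{proof}

\section{The Constituent Forms}\label{sec:Forms}

In this section we attach to a connection a family of closed $3$--forms on $X$. They are bounded pointwise by the energy density, and they count the constituents of the different types with adjustable weights.

\subsection{Test fields}

\begin{definition}
A \emph{test field of level $\ell\in\R$} is a smooth map $f\colon\Lie{h}\ra\Lie{h}$ with $f(wx)=w_\ell f(x)$ for all $w\in\widehat{W}$. It is \emph{adapted} to $\omega\in A^+$ if it is constant near $\omega$. Its \emph{weights} are then the coordinates $\xi_\mu$ of $(\ell,f(\omega))$.
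\end{definition}

Test fields form a vector space, and $\id$ has level $1$. If $w$ is the reflection in the hyperplane $\{\alpha+k=0\}$, $k\in\Z$, then
\[
x-wx=(\alpha(x)+k)\,\alpha^\vee,\qquad f(x)-f(wx)=(\alpha(f(x))+\ell k)\,\alpha^\vee .
\]
Hence
\begin{equation}\label{eq:Walls}
|\alpha(f(x))+\ell k|\leq\Lip(f)\,|\alpha(x)+k|.
\end{equation}
In particular the weights of an adapted field vanish for $\mu\notin I(\omega)$. Also $|\ell|\leq\Lip(f)$, since $f(x+\lambda)=f(x)+\ell\lambda$ for $\lambda\in\Lambda$.

The map $f-\ell\,\id$ is a $W$--invariant vector field on $T$. By a theorem of Michor \cite{Michor}, every smooth $W$--invariant form on $T$ is the restriction of a smooth form on $G$ that is basic for conjugation. Applying this to $1$--forms gives a smooth equivariant map $v\colon G\ra\Lie{g}$ with $v(e^{2\pi x})=f(x)-\ell x$. Given a connection $\A$, the section $\sigma_f=v(U)$ of $\ad P$ is smooth and parallel along the fibres. We define
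\begin{equation}\label{eq:Def:J}
\beta_f(\A)=\frac{1}{2\pi}\fint\langle\sigma_f,F_X\rangle,\qquad J_f(\A)=\ell\,\pi_\ast c_2(\A)+d\beta_f(\A).
\end{equation}
The $3$--form $J_f$ is closed, gauge invariant and linear in $f$. It represents $\ell\,\pi_\ast c_2(P)$.

\begin{prop}\label{prop:Pointwise}
On each fibre of $\pi$ there is an operator $\mathcal{M}_f$ on sections of $\ad P$, of $L^2$--norm at most $\Lip(f)$, such that
\begin{equation}\label{eq:Formula:J}
J_f=\frac{1}{2\pi}\fint\langle\mathcal{M}_fE\wedge F_X\rangle+\frac{1}{2\pi}\fint\langle\sigma_f,E\rangle\wedge d\theta .
\end{equation}
In a gauge where $\Phi=h$ on the fibre, $\mathcal{M}_f$ acts on constant $\Lie{h}$--valued sections as $df_h$. For every simple unit $3$--vector $\nu$,
\begin{equation}\label{eq:Bound:J}
|J_f(\nu)|\leq\Lip(f)\,e_\epsilon(\A)+C|d\theta|\fint|E| .
\end{equation}
\end{prop}
\begin{proof}
On a fibre, $\sigma_f$ is a smooth $LG$--equivariant function of $\Phi\in L\Lie{g}$. Let $D\sigma_f$ be its derivative and put $\mathcal{M}_f=\ell+D\sigma_f$. Over a path in $X$ we can choose a gauge with $A=0$. Then \eqref{eq:E} shows that $d_\A\sigma_f=D\sigma_f(E)$. Now average the identity $d\langle\sigma_f,F\rangle=\langle d_\A\sigma_f\wedge F\rangle$ over the circle and take horizontal parts. This gives
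\[
d\fint\langle\sigma_f,F_X\rangle=\fint\langle d_\A\sigma_f\wedge F_X\rangle+\fint\langle\sigma_f,E\rangle\wedge d\theta,
\]
which is \eqref{eq:Formula:J}.

The statement about constant sections holds because $\sigma_f=f(x)-\ell x$ when $\Phi$ is a constant $x\in\Lie{h}$. To bound the norm we may assume that $\Phi=h$ and, by continuity, that $h\in\mathring{A}^+$. An infinitesimal gauge transformation $\eta$ changes $\Phi$ by $\nabla_t\eta$ and $\sigma_f$ by $[\sigma_f,\eta]$, so $D\sigma_f(\nabla_t\eta)=[\sigma_f,\eta]$. Hence $\mathcal{M}_f$ preserves the orthogonal Fourier decomposition of $L\Lie{g}\otimes\mathbb{C}$ and acts as
\[
df_h\ \text{ on }\Lie{h},\qquad \ell\ \text{ on }e^{ikt}\Lie{h}\ (k\neq 0),\qquad \frac{\alpha(f(h))+\ell k}{\alpha(h)+k}\ \text{ on }e^{ikt}\Lie{g}_\alpha .
\]
By \eqref{eq:Walls} each of these has norm at most $\Lip(f)$. Finally, \eqref{eq:Bound:J} follows from the Cauchy--Schwarz inequality in the $3$--plane of $\nu$ and from $2ab\leq\epsilon^{-1}a^2+\epsilon b^2$.
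\end{proof}

The next proposition is the reason why constituents of different types cannot cancel.

\begin{prop}\label{prop:Extension}
Let $\omega\in A^+$ and $\delta>0$. Given real numbers $\xi_\mu$ with $|\xi_\mu|\leq\omega_\mu$ for all $\mu$, there is a test field adapted to $\omega$ with weights $\xi_\mu$ and $\Lip(f)\leq 1+\delta$.
\end{prop}
\begin{proof}
Let $(\ell,\xi)$ be the point with coordinates $\xi_\mu$, and let $p_\mu$ be the vertex of $A^+$ opposite the wall $\mu$. Then $(\ell,\xi)=\sum m_\mu\xi_\mu(1,p_\mu)$. For $w\in\widehat{W}$ it follows that
\[
w_\ell\,\xi-\xi=\sum m_\mu\xi_\mu(wp_\mu-p_\mu),\qquad w\omega-\omega=\sum m_\mu\omega_\mu(wp_\mu-p_\mu).
\]
For $a,b\in A^+$, inequality \eqref{eq:Dirichlet} gives
\[
2\langle wa-a,wb-b\rangle=|a-wb|^2+|wa-b|^2-2|a-b|^2\geq 0 .
\]
So the Gram matrix of the vectors $wp_\mu-p_\mu$ has non-negative entries. Since $|\xi_\mu|\leq\omega_\mu$, we conclude that $|w_\ell\,\xi-\xi|\leq|w\omega-\omega|$. Thus $w\omega\mapsto w_\ell\,\xi$ is a well-defined $1$--Lipschitz map on the orbit of $\omega$.

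This orbit is uniformly discrete. For small $r$, the map equal to $w_\ell\,\xi$ on each ball $B_{2r}(w\omega)$ is therefore $(1+\delta)$--Lipschitz. By Kirszbraun's theorem \cite[2.10.43]{Federer} it has $(1+\delta)$--Lipschitz extensions to $\Lie{h}$. These form a convex set, compact for locally uniform convergence, on which $\widehat{W}$ acts affinely by $f\mapsto w_\ell^{-1}\circ f\circ w$. The abelian group $\Lambda$ has a fixed point by the Markov--Kakutani theorem. Averaging it over $W$ gives an equivariant extension. Convolution with a radial mollifier supported in $B_r$ preserves equivariance, the Lipschitz bound and the value $\xi$ on $B_r(\omega)$.
\end{proof}

By scaling, any real numbers indexed by $I(\omega)$ are the weights of some adapted test field. We write $f_\omega$ for an adapted field with weights $\omega_\mu$. It has level $1$ and equals $\omega$ near $\omega$.

\subsection{Charges}

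Fix $\omega\in A^+$, and let $\mathcal{F}_\omega\subset L\Lie{g}$ be the set of Higgs fields with $h=\omega$. It is the $LG$--orbit of $\omega$, and $\Phi\mapsto\Phi+\sigma_{f_\omega}$ is a smooth retraction of a neighbourhood onto it. We call a connection a \emph{vacuum} over a subset of $X$ if $h\equiv\omega$ and $E\equiv 0$ there. By \eqref{eq:Formula:J}, the forms $J_f$ vanish for a vacuum.

\begin{lemma}\label{lem:Vacuum}
Suppose that $h\equiv\omega$. There is a unique horizontal $1$--form $b$ with values in $\ad P$ that is orthogonal to $\ker\nabla_t$ on each fibre and satisfies $\nabla_tb=E$. It is smooth, $\fint|b|^2\leq C(\omega)\fint|E|^2$, and $\A+b$ is a vacuum.
\end{lemma}
\begin{proof}
By \eqref{eq:E}, $E$ takes values in the tangent space of $\mathcal{F}_\omega$, which is the image of $\nabla_t$. On every fibre $\nabla_t$ is conjugate to the skew-adjoint operator $\partial_t+[\omega,\,\cdot\,]$. It therefore has a kernel of constant dimension and a fixed spectral gap. Adding $b$ to $\A$ changes $E$ by $-\nabla_tb$.
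\end{proof}

In the rest of this section $\theta=dt$ and bundles are trivialised. Then $J_f$ has a natural primitive, the sum of $\beta_f$ and a multiple of the fibre integral of the Chern--Simons form. For a connection $\A$ on $S^2\times S^1$, let $\mathcal{C}_f(\A)$ be the integral of this primitive over $S^2$. It equals $\int_{B^3}J_f$ for any extension of $\A$ to $B^3\times S^1$. For a path $\A_s=A_s+\Phi_s\,dt$, Stokes' theorem and \eqref{eq:Formula:J} give
\begin{equation}\label{eq:Variation}
\frac{d}{ds}\mathcal{C}_f(\A_s)=\frac{1}{2\pi}\int_{S^2}\fint\Big(\langle\mathcal{M}_f\dot{\Phi},F_X\rangle-\langle\mathcal{M}_fE\wedge\dot{A}\rangle\Big).
\end{equation}

\subsubsection*{The fundamental calorons} We recall the building blocks of \cite[\S 3]{FR} in loop group notation. Let $\rho_\mu\colon\Lie{su}_2\ra L\Lie{g}$ be the root embedding that sends $\mathbf{i}=\mathrm{diag}(i,-i)$ to $\alpha_\mu^\vee$. For $\mu\geq 1$ it consists of constant loops. For $\mu=0$ it uses the root spaces $e^{\pm it}\Lie{g}_{\pm\alpha_0}$. Let $\mu\in I(\omega)$ and put
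\[
a=\omega_\mu/|\alpha_\mu^\vee|^2,\qquad\omega'=\omega-a\,\alpha_\mu^\vee .
\]
The image of $\rho_\mu$ lies in the kernel of $\partial_t+[\omega',\,\cdot\,]$. Given an $SU(2)$ connection $A$ and Higgs field $\phi$ on $\R^3$, the connection
\[
\B=\rho_\mu A+(\omega'+\rho_\mu\phi)\,dt
\]
therefore has $F_X=\rho_\mu F_A$ and $E=\rho_\mu d_A\phi$. Take for $(A,\phi)$ the BPS monopole of charge $1$ with $\phi$ asymptotic to $a\,\mathbf{i}$. Then $\B$ is anti-self-dual for $g_1$, and Stokes' theorem gives
\begin{equation}\label{eq:BPS}
\YM_1(\B)=\int_{\R^3}\pi_\ast c_2(\B)=\frac{|\alpha_\mu^\vee|^2}{4\pi}\int_{S^2_\infty}\langle\phi,F_A\rangle=\omega_\mu .
\end{equation}
For $\gamma\in\Lambda$ let $A^\gamma$ be the Dirac connection on $\R^3\setminus\{0\}$, with curvature $\frac12\gamma\dv_{S^2}$. In an abelian gauge at infinity, $\B$ differs from $A^{\alpha_\mu^\vee}+\omega\,dt$ by $-\frac{1}{2r}\alpha_\mu^\vee dt$ and exponentially small terms. Cutting these off at radius $R$ changes the energy by $O(R^{-1})$ and does not change the integral of $\pi_\ast c_2$. We call the result a \emph{truncated} constituent of type $\mu$. It is a vacuum outside a ball, and its Higgs field on a large sphere defines a class $S_\mu\in\pi_2(\mathcal{F}_\omega)$.

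\begin{prop}\label{prop:Charges}
The space $\mathcal{F}_\omega$ is simply connected, and $\pi_2(\mathcal{F}_\omega)$ is free abelian on the classes $S_\mu$, $\mu\in I(\omega)$. If $\A$ is a vacuum on $S^2\times S^1$ whose Higgs field represents $\sum n_\mu S_\mu$, then $\mathcal{C}_f(\A)=\sum\xi_\mu n_\mu$ for every adapted test field with weights $\xi_\mu$.
\end{prop}
\begin{proof}
We have $\mathcal{F}_\omega=LG/Z$, where $Z$ is isomorphic to the centraliser of $e^{2\pi\omega}$. This group is connected and its simple roots are the $\alpha_\nu$ with $\nu\notin I(\omega)$. The group $LG$ is connected and simply connected. So $\pi_1(\mathcal{F}_\omega)=0$ and there is an exact sequence
\[
0\ra\pi_3(G)=\Z\ra\pi_2(\mathcal{F}_\omega)\ra\pi_1(Z)=\Lambda/\langle\alpha_\nu^\vee:\nu\notin I(\omega)\rangle\ra 0 .
\]
Up to a sign independent of $\mu$, the second map sends $S_\mu$ to $\alpha_\mu^\vee$.

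Suppose a map from a $3$--manifold to $\mathcal{F}_\omega$ is the Higgs field of a vacuum on the boundary. By Lemma \ref{lem:Vacuum} this vacuum extends over the interior, where $J_f=0$. Hence $\mathcal{C}_f$ induces a homomorphism $\pi_2(\mathcal{F}_\omega)\ra\R$. Put $\xi=f(\omega)$. For a truncated constituent $\sigma_f=\xi-\ell\omega$ at infinity, so \eqref{eq:Def:J} and \eqref{eq:BPS} give
\[
\mathcal{C}_f(S_\mu)=\ell\omega_\mu+\langle\xi-\ell\omega,\alpha_\mu^\vee\rangle=\xi_\mu .
\]
Since the weights are arbitrary, the $S_\mu$ are independent.

A generator of $\pi_3(G)$ is represented by a gauge transform of the flat connection $\omega\,dt$ of degree $\pm 1$, on which $\mathcal{C}_f=\pm\ell$. The class $\sum_{\mu\in I(\omega)}m_\mu S_\mu$ maps to zero in $\pi_1(Z)$, and on it $\mathcal{C}_f=\ell$. So this class generates $\pi_3(G)$. The images of the $S_\mu$ generate $\pi_1(Z)$, so the $S_\mu$ generate $\pi_2(\mathcal{F}_\omega)$.
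\end{proof}

We call the integers $n_\mu$ the \emph{charges}. They are defined for any connection over a $3$--ball that is a vacuum on the boundary.

\begin{lemma}\label{lem:Trial}
Let $n_\mu$, $\mu\in I(\omega)$, be integers, let $\gamma=\sum n_\mu\alpha_\mu^\vee$ and let $\delta>0$. There is a connection $\B$ on $\R^3\times S^1$ that is isomorphic to $A^\gamma+\omega\,dt$ outside a ball, has charges $n_\mu$ and satisfies $\YM_1(\B)\leq\sum\omega_\mu|n_\mu|+\delta$.
\end{lemma}
\begin{proof}
Pulling back a truncated constituent by $x\mapsto -x$ reverses its charge and preserves its energy. Place $|n_\mu|$ truncated constituents of type $\mu$ and of the appropriate sign at points $p_j$ with mutual distances at least $L$. Away from fixed balls about the $p_j$, use $\omega\,dt$ plus the sum of their Dirac connections. Near $p_j$ the other summands are $O(L^{-2})$ in a radial gauge, and we cut them off in a fixed annulus. The cross terms in the energy are $O(L^{-1})$. At a much larger radius $L'$ interpolate to $A^\gamma+\omega\,dt$, at a cost $O(1/L')$. The result is a vacuum outside the balls, so the charges add by Proposition \ref{prop:Charges}.
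\end{proof}

\subsection{The sharp energy bound}

Let $\omega\in\mathring{A}^+$, let $n_0,\dots,n_\rk\in\Z$ and put $\gamma=\sum n_\mu\alpha_\mu^\vee$. Following \cite[\S 2]{FR}, let $\mathcal{A}_\epsilon(\omega,\gamma,n_0)$ be the space of connections on $\R^3\times S^1$ of instanton number $n_0$ which, in a framing at infinity, have the form
\[
A^\gamma+\big(\omega-\tfrac{\epsilon}{2r}\gamma\big)dt+a,\qquad|\nabla^ka|=O(r^{-1-k+\nu})\quad\text{for some }\nu<0 .
\]
The instanton number is characterised by the Chern--Weil formula $\int c_2(\A)=n_0+\langle\omega,\gamma\rangle=\sum\omega_\mu n_\mu$.

\begin{theorem}\label{thm:Bogomolny}
The infimum of $\YM_\epsilon$ on $\mathcal{A}_\epsilon(\omega,\gamma,n_0)$ is $\sum\omega_\mu|n_\mu|$. In particular, if this space contains an anti-self-dual connection then $n_\mu\geq 0$ for all $\mu$.
\end{theorem}
\begin{proof}
Let $f$ be adapted to $\omega$, with $f(\omega)=\xi$. The integral of $\beta_f$ over large spheres tends to $\langle\xi-\ell\omega,\gamma\rangle$. Hence $\int J_f=\ell n_0+\langle\xi,\gamma\rangle=\sum\xi_\mu n_\mu$. Apply Proposition \ref{prop:Extension} with $\xi_\mu=\mathrm{sign}(n_\mu)\,\omega_\mu$. Then \eqref{eq:Bound:J} gives $\sum\omega_\mu|n_\mu|\leq(1+\delta)\YM_\epsilon(\A)$ for every $\delta>0$.

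For the opposite inequality, rescale to $\epsilon=1$ and use Lemma \ref{lem:Trial}. The term $-\frac{1}{2r}\gamma\,dt$ can be restored beyond a large radius at an arbitrarily small cost. Finally, an anti-self-dual connection has $\YM_\epsilon=\sum\omega_\mu n_\mu$.
\end{proof}

\section{Compactness}\label{sec:Compactness}

We return to a general circle bundle. The forms $J_f$ give the notion of convergence that we use.

\begin{definition}\label{def:Constituents}
Let $\epsilon_i\ra 0$ and let $\A_i$ be connections with $e_{\epsilon_i}(\A_i)$ bounded in $L^1_{\rm loc}$. The sequence has \emph{holonomy} $\omega$ and \emph{constituents} $Q_\mu$, $\mu\in I(\omega)$, if $h_i\ra\omega$ in $L^2_{\rm loc}$ and
\[
J_f(\A_i)\rightharpoonup\sum_{\mu\in I(\omega)}\xi_\mu Q_\mu
\]
as currents, for every test field $f$ adapted to $\omega$ with weights $\xi_\mu$.
\end{definition}

\subsection{Quantisation on spheres}

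The main step is to show that $\mathcal{C}_f$ is nearly quantised on a sphere where the energy is bounded. Such a bound does not make $h$ uniformly close to $\omega$, since $W^{1,2}$ does not embed in $L^\infty$ in dimension $2$. We correct this with the Yang--Mills heat flow on $S^2\times S^1$.

\begin{lemma}\label{lem:Sphere}
Let $\epsilon_i\ra 0$ and let $\A_i$ be connections on the trivial bundle over $S^2\times S^1$. Suppose that $\int_{S^2}e_{\epsilon_i}(\A_i)$ is bounded and that $h_i\ra\omega$ in $L^2(S^2)$. Then there are integers $n_\mu^i$, $\mu\in I(\omega)$, such that $\mathcal{C}_f(\A_i)-\sum\xi_\mu n^i_\mu\ra 0$ for every adapted test field $f$.
\end{lemma}
\begin{proof}
We drop the index $i$. Unless stated otherwise, norms refer to the metric $\epsilon^{-2}g_{S^2}+dt^2$, which has uniformly bounded geometry. The energy bound says that $\|F\|^2_{L^2}\leq C\epsilon$. We deform $\A$ to a vacuum in three steps, changing $\mathcal{C}_f$ by $O(\epsilon)$.

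First run the Yang--Mills heat flow $\dot{\A}=-d_\A^\ast F$ for $s\in[0,1]$. On a closed $3$--manifold it exists for all time \cite{Rade}. The norm $\|F(s)\|_{L^2}$ decreases and $\int_0^1\|\dot{\A}\|^2_{L^2}\,ds\leq C\epsilon$. The right-hand side of \eqref{eq:Variation} is at most $C\|\dot{\A}\|_{L^2}\|F\|_{L^2}$, so $\mathcal{C}_f$ changes by $O(\epsilon)$.

Along the flow, Bochner's formula gives $(\partial_s+\Delta)|F|\leq C|F|+C|F|^2$, where $\Delta=d^\ast d$. For $s\leq 1$ the heat semigroup maps $L^2$ to $L^\infty$ with norm at most $Cs^{-3/4}$. By Duhamel's formula,
\[
\|F(s)\|_{L^\infty}\leq C\epsilon^{1/2}s^{-3/4}+C\epsilon^{1/2}\int_0^s(s-s')^{-3/4}\|F(s')\|_{L^\infty}\,ds' .
\]
Thus $m=\sup_{s\leq 1}s^{3/4}\|F(s)\|_{L^\infty}$ satisfies $m\leq C\epsilon^{1/2}(1+m)$, and $m\leq C\epsilon^{1/2}$ for small $\epsilon$. At time $1$ it follows that $\|F\|_{L^3}\leq C\epsilon^{1/2}$. By \eqref{eq:dh} and scaling, $\|dh\|_{L^3(S^2,g_{S^2})}\leq C\epsilon^{1/6}$. Morrey's inequality shows that $h$ has oscillation $O(\epsilon^{1/6})$. Since $|\dot{h}|\leq C\fint|\dot{\Phi}|$, the flow moves $h$ by $O(\epsilon^{3/2})$ in $L^2(S^2,g_{S^2})$. So after the flow $h\ra\omega$ uniformly.

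Next replace $\Phi$ by $\Phi+s\,\sigma_{f_\omega}$ for $s\in[0,1]$. In a gauge where $\Phi=h$ on a given fibre, this is the segment from $h$ to $\omega$. For small $\epsilon$ it lies in the region where $f$ is constant. Hence $\mathcal{M}_f\dot{\Phi}=df(\omega-h)=0$, and $\mathcal{C}_f$ does not change by \eqref{eq:Variation}. The form $E$ is replaced by $\mathcal{M}_{f_\omega}E$. So now $h\equiv\omega$, and still $\|E\|^2_{L^2}\leq C\epsilon$.

Finally take the path $\A+sb$ with $b$ as in Lemma \ref{lem:Vacuum}. Along it $\dot{\Phi}=0$ and $E$ is multiplied by $1-s$. So $\mathcal{C}_f$ changes by at most $C\|E\|_{L^2}\|b\|_{L^2}=O(\epsilon)$. The endpoint is a vacuum that does not depend on $f$, and Proposition \ref{prop:Charges} applies.
\end{proof}

\subsection{The constituent cycles}

We use the rectifiable slices theorem \cite{White,Jerrard}. It states that a locally normal $k$--current in an open subset of $\R^n$ is integer rectifiable if, for every orthogonal projection onto a $k$--plane, almost every slice is a locally finite sum of Dirac masses with integer coefficients.

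\begin{theorem}\label{thm:Compactness}
Let $\epsilon_i\ra 0$ and let $\A_i$ be connections on $G$--bundles $P_i\ra M$ with $e_{\epsilon_i}(\A_i)$ bounded in $L^1_{\rm loc}$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item The sequence has a holonomy $\omega\in A^+$ and constituents $Q_\mu$, which are integral $(n-3)$--cycles.
\item The measures $e_{\epsilon_i}(\A_i)\dv_g$ converge weakly to a measure $\mathfrak{e}\geq\sum\omega_\mu\|Q_\mu\|$.
\item If $X$ is closed and $P_i=P$, then $Q_\mu$ is Poincar\'e dual over $\R$ to $m_\mu\,\pi_\ast c_2(P)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{lem:Holonomy} provides $\omega$. For $\mu\in I(\omega)$ choose an adapted field $f^\mu$ whose $\mu$th weight is $1$ and whose other weights vanish. By \eqref{eq:Bound:J} the closed forms $J_{f^\mu}(\A_i)$ are bounded in $L^1_{\rm loc}$. Along a subsequence they converge to a cycle $Q_\mu$ of locally finite mass, and the energy densities converge to a measure $\mathfrak{e}$. Since $f^\mu$ has level $m_\mu$, we obtain (3).

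If $f$ is any adapted field, then $f'=f-\sum\xi_\mu f^\mu$ has level $0$ and vanishes near $\omega$. So $J_{f'}=d\beta_{f'}$, where $\beta_{f'}$ is supported in a set $\{|h_i-\omega|\geq r\}$. By Lemma \ref{lem:Holonomy} and the Cauchy--Schwarz inequality, on compact sets
\begin{equation}\label{eq:Bad:Set}
\int_{\{|h_i-\omega|\geq r\}}\fint|F_X|\leq C\epsilon_i^{\frac{n}{2(n-2)}}\epsilon_i^{-\frac12}=C\epsilon_i^{\frac{1}{n-2}}\ra 0 .
\end{equation}
Hence $J_{f'}(\A_i)\rightharpoonup 0$, and the $Q_\mu$ satisfy Definition \ref{def:Constituents}.

\emph{Integrality.} This is a local question, so we work in a chart over which $\theta=dt+a$. Replacing $\theta$ by $dt$ changes $F_X$ by $E\wedge a$. This preserves the energy bound and changes $\beta_f$ by a term tending to zero in $L^1_{\rm loc}$. We may therefore assume $\theta=dt$. Then $J_f$ commutes with restriction to submanifolds of $X$.

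Fix an orthogonal splitting $\R^n=\R^{n-3}\times\R^3$, let $z$ be the first coordinate, and write $J_i=J_{f^\mu}(\A_i)$. For a test function $\zeta$ on $\R^3$, the functions $z\mapsto\int_{\{z\}\times\R^3}\zeta J_i$ are bounded in $W^{1,1}_{\rm loc}$, because $J_i$ is closed and bounded in $L^1_{\rm loc}$. So they converge in $L^1_{\rm loc}$. Using a countable dense set of $\zeta$ and Fatou's lemma, we find for almost every $z$ a subsequence with the following properties on $\{z\}\times\R^3$. The energy is locally bounded, $h_i\ra\omega$ in $L^2_{\rm loc}$, the restrictions of $J_i$ converge weakly to the slice $q$ of $Q_\mu$, and their absolute values converge weakly to some measure.

Fix a point $x$ of this slice. For almost every small $r$, the last measure does not charge $\partial B_r(x)$, and a further subsequence satisfies the hypotheses of Lemma \ref{lem:Sphere} on $\partial B_r(x)$. Therefore
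\[
q(B_r(x))=\lim\int_{B_r(x)}J_i\in\Z .
\]
Letting $r\ra 0$ shows that $q(\{x\})\in\Z$, so the atoms of $q$ are locally finite. If $x$ is not an atom, then $q(B_r(x))=0$ for almost all small $r$. By the Besicovitch differentiation theorem $q$ vanishes off its atoms. The rectifiable slices theorem now gives (1).

\emph{The lower bound.} Two rectifiable sets have the same tangent planes almost everywhere on their intersection. So all the $Q_\mu$ are carried by one oriented rectifiable set $N$, on which they have integer multiplicities $n_\mu$, possibly zero or negative. Choose signs $s_\mu=\pm 1$ and put $Q^s=\sum s_\mu\omega_\mu Q_\mu$. Apply Proposition \ref{prop:Extension} with $\xi_\mu=s_\mu\omega_\mu$. In \eqref{eq:Bound:J} the last term tends to zero in $L^1_{\rm loc}$. Letting $i\ra\infty$ and then $\delta\ra 0$, we obtain
\[
|Q^s(\eta)|\leq\int|\eta|\,d\mathfrak{e}
\]
for every continuous compactly supported field $\eta$ of simple $(n-3)$--covectors. The orientation of $Q^s$ is simple almost everywhere, so differentiation of measures gives
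\[
\mathfrak{e}\geq\|Q^s\|=\Big|\sum s_\mu\omega_\mu n_\mu\Big|\,\mathcal{H}^{n-3}|_N .
\]
Partition $N$ according to the signs of the $n_\mu$ and use the matching $s$ on each piece. This proves (2).
\end{proof}

\begin{remark*}
For an $S^1$--invariant connection $A+\phi\,dt$ on $X\times S^1$, the energy \eqref{eq:Energy} is the Yang--Mills--Higgs functional $\frac{1}{4\pi}\int\epsilon|F_A|^2+\epsilon^{-1}|d_A\phi|^2$. So Theorem \ref{thm:Compactness} also gives a compactness theorem and a lower bound of the type proved in \cite{PPS} for structure groups of any rank.
\end{remark*}

\section{Approximate Solutions}\label{sec:Recovery}

In this section $X$ is closed, $P\ra M$ is fixed and $c=\pi_\ast c_2(P)$. We show that the lower bound of Theorem \ref{thm:Compactness} is always attained.

\begin{theorem}\label{thm:Recovery}
Suppose that $H^3(X;\Z)$ is torsion-free. Let $\omega\in A^+$ and let $Q_\mu$, $\mu\in I(\omega)$, be integral cycles Poincar\'e dual to $m_\mu c$. For any sequence $\epsilon_i\ra 0$ there are smooth connections $\A_i$ on $P$, with holonomy $\omega$ and constituents $Q_\mu$, such that $\YM_{\epsilon_i}(\A_i)\ra\sum\omega_\mu\Mass(Q_\mu)$.
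\end{theorem}

The proof occupies the next two subsections. We construct one connection with the right topology, and pull it back by maps that expand an $\epsilon$--neighbourhood of the cycles.

\subsection{The initial connection}

Fix a smooth triangulation of $X$. Every integral cycle is a flat limit of homologous cycles that are simplicial for subdivisions of the triangulation, with convergence of masses. This is the approximation theorem \cite[4.2.20]{Federer}, which is stated for Euclidean space. To transfer it, embed the triangulated manifold simplexwise linearly in some $\R^k$, approximate there, and push back by a piecewise linear neighbourhood retraction. At almost every point of the cycle, each adjacent linear piece of the retraction is the identity on the tangent plane. So the masses still converge, by Reshetnyak's theorem.

By a diagonal argument we may therefore assume that $Q_\mu=\sum_\tau n_\mu(\tau)\,\tau$, where $\tau$ runs over the oriented $(n-3)$--simplices of one triangulation. By Theorem \ref{thm:Compactness}, it is enough to find for each $\delta>0$ a family $\A_\epsilon$ with the right holonomy and constituents such that
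\begin{equation}\label{eq:Goal}
\limsup_{\epsilon\ra 0}\YM_\epsilon(\A_\epsilon)\leq\sum_\tau\Big(\sum_\mu\omega_\mu|n_\mu(\tau)|+2\delta\Big)\mathcal{H}^{n-3}(\tau).
\end{equation}

Let $K$ be the $(n-3)$--skeleton and $K^\ast$ the $2$--skeleton of the dual cell decomposition. The complement of $K$ deformation retracts onto $K^\ast$. Let $\tau^\ast$ be the $3$--cell dual to $\tau$, so that $\partial\tau^\ast\subset K^\ast$.

The connections with $h=\omega$ on the fibres of $\pi$ form a bundle over $X$ with fibre $\mathcal{F}_\omega$ and connected structure group $LG\rtimes S^1$. By Proposition \ref{prop:Charges} it has sections over $K^\ast$. The obstruction cocycle of a section assigns to $\tau^\ast$ the charges on $\partial\tau^\ast$. These cocycles fill out a single class $(o_\mu)\in H^3(X;\Z)^{I(\omega)}$ \cite[\S\S 32--33]{Steenrod}.

To compute this class, extend a section smoothly over $X\setminus K$. By Lemma \ref{lem:Vacuum}, outside a thin neighbourhood of $K$ it is the Higgs field of a smooth connection on $P$ that is a vacuum there. For this connection $\int_{\tau^\ast}J_f=\sum\xi_\mu o_\mu(\tau^\ast)$ by Proposition \ref{prop:Charges}. (The dependence of $\beta_f$ on $\theta$ disappears where $E=0$.) Since $J_f$ represents $\ell c$, we get $o_\mu=m_\mu c$ over $\R$. As there is no torsion, this holds over $\Z$. We can therefore choose a section over $X\setminus K$ whose charges round each $\tau$ are $n_\mu(\tau)$.

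Let $\B_\tau$ be given by Lemma \ref{lem:Trial} for these charges and the given $\delta$. Choose $R$ so that every $\B_\tau$ has its asymptotic form on $\{|y|\geq R/4\}$. For small $\varrho>0$ put $V=\{x\in X:\mathrm{dist}(x,K)>\varrho\}$. Identify $\overline{B}_R$ with the normal geodesic ball of radius $2\varrho$ at the barycentre of $\tau$, oriented like $\tau^\ast$, and let $j_\tau\colon\overline{B}_R\ra M$ be a lift of this embedding. If $\varrho$ is small enough, then the balls are disjoint, $K^\ast\subset V$, and $V$ meets each ball in $\{|y|>R/2\}$. Moreover $\pi\circ j_\tau$ is homotopic to $\tau^\ast$ as a map of pairs $(B^3,S^2)\ra(X,V)$.

On the boundary of each ball our section has the same charges as $\B_\tau$. By the homotopy extension property we can deform it to agree with the Higgs field of $\B_\tau$ on $\{R/4\leq|y|\leq R\}$. A partition of unity and Lemma \ref{lem:Vacuum} then give a smooth connection $\A^\circ$ on $P$ such that
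\begin{enumerate}
\item $\A^\circ$ is a vacuum over $V$;
\item the pull-back of $\A^\circ$ by $(y,t)\mapsto j_\tau(y)e^{it}$ is isomorphic to $\B_\tau$ on $\overline{B}_R\times S^1$.
\end{enumerate}

\subsection{Concentration}

In the barycentric subdivision, every point of $X$ has the form $(1-s)p+sq$ with $p\in K$, $q\in K^\ast$ and $s\in[0,1]$. The function $s$ is comparable to the distance from $K$. If $p$ lies in the interior of $\tau$ and $0<s<1$, then $q\in\partial\tau^\ast$. We regard $y=sq$ as a point of the cone $C_\tau$ over $\partial\tau^\ast$.

Choose a section of $M$ over $\tau$ and extend it by parallel transport along the segments from $p$ to $q$. This gives a Lipschitz lift $\varsigma\colon\tau\times C_\tau\ra M$ of the map $(p,sq)\mapsto(1-s)p+sq$. Choose also an orthonormal frame of the normal bundle of $\tau$, oriented like $\tau^\ast$. Let $N_p(sq)\in\R^3$ be $s$ times the normal component of the initial velocity of the segment from $p$ to $q$. Then $N_p$ is a piecewise linear homeomorphism of $C_\tau$ onto a neighbourhood of $0$, depending smoothly on $p\in\tau$.

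Fix $R'$ with $|R'N_p(q)|\geq R$ for all $\tau$, $p\in\tau$ and $q\in\partial\tau^\ast$. Let $\mathrm{ret}\colon\R^3\ra\overline{B}_R$ be the radial retraction, and put
\[
\varsigma'(p,y)=j_\tau\big(\mathrm{ret}(R'N_p(y))\big).
\]
Both $\varsigma$ and $\varsigma'$ send $\tau\times\partial\tau^\ast$ into $\pi^{-1}(V)$. Their projections to $X$ are homotopic as maps of pairs, since $\tau$ is contractible and $N_p$ has degree $1$. The homotopy lifts to $M$, and any two lifts of a map on the contractible space $\tau\times C_\tau$ are homotopic through lifts. So there is a Lipschitz homotopy of pairs
\[
H_\tau\colon[0,1]\times(\tau\times C_\tau,\tau\times\partial\tau^\ast)\ra(M,\pi^{-1}(V))
\]
from $\varsigma$ to $\varsigma'$.

Let $\chi_\tau\colon\tau\ra[0,1]$ be a cut-off function supported in the interior of $\tau$, to be chosen last. Let $\zeta(s)$ be a cut-off function equal to $1$ for $s\leq\frac13$ and to $0$ for $s\geq\frac23$. Put $s_\epsilon=\min\{1,s/(R'\epsilon)\}$ and define
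\begin{equation}\label{eq:Psi}
\Psi_\epsilon\big(\varsigma(p,sq)\,e^{it}\big)=H_\tau\big(\chi_\tau(p)\zeta(s),\,p,\,s_\epsilon q\big)\,e^{it}.
\end{equation}
Where $\chi_\tau\zeta=0$, this map moves a point along its segment from $s$ to $s_\epsilon$ by parallel transport. That description does not involve $\tau$, so \eqref{eq:Psi} defines a Lipschitz $S^1$--equivariant map $\Psi_\epsilon\colon M\ra M$. It is homotopic to the identity, so $\Psi_\epsilon^\ast P\cong P$. We set $\A_\epsilon=\Psi_\epsilon^\ast\A^\circ$.

The connection $\A_\epsilon$ need not be smooth. However, for fixed $\epsilon$ we can approximate $\Psi_\epsilon$ by smooth equivariant maps, uniformly and in every $W^{1,k}$ with $k<\infty$. Then $h$, the energy and the forms $J_f$ converge. So it suffices to estimate $\A_\epsilon$.

\subsubsection*{Estimates of the energy} Below, $C$ does not depend on the functions $\chi_\tau$, while $C_\chi$ may. On horizontal unit vectors, the derivative of $\Psi_\epsilon$ has $g_1$--norm at most $C(\epsilon+s)^{-1}+C_\chi$. For $s\geq R'\epsilon$ the image of $\Psi_\epsilon$ lies over $V$, so $\A_\epsilon$ is a vacuum there. Hence for small $\epsilon$
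\begin{equation}\label{eq:Crude}
e_\epsilon(\A_\epsilon)\leq C\epsilon\,(\epsilon+s)^{-4}+C_\chi\,\epsilon .
\end{equation}
The volume form is bounded by $Cs^2\,ds\,dq\,dp$. So the region where $p\in\tau$ and $\chi_\tau(p)\neq 1$ contributes at most $C\,\mathcal{H}^{n-3}(\{\chi_\tau\neq 1\})+o(1)$. We choose $\chi_\tau$ to make the first term smaller than $\delta\,\mathcal{H}^{n-3}(\tau)$. The region $s\geq\frac13$ contributes $o(1)$.

On the remaining region, $\A_\epsilon$ is the pull-back of $\B_\tau$ by $(p,y,t)\mapsto(\epsilon^{-1}N_p(y),t)$. Here we use that $\B_\tau$ is radially invariant outside $B_R$. Up to an error $O(s)$, the differential of $(p,y)\mapsto N_p(y)$ is the orthogonal projection onto the normal space of $\tau$. Also $\theta-dt$ is bounded. Substitute $\epsilon^{-1}N_p(y)$ as the variable of integration and use dominated convergence, justified by \eqref{eq:Crude}. The energy of this region tends to $\mathcal{H}^{n-3}(\{\chi_\tau=1\})\,\YM_1(\B_\tau)$. With Lemma \ref{lem:Trial}, this proves \eqref{eq:Goal}.

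\subsubsection*{The constituents} We have $h=\omega$ and $J_f(\A_\epsilon)=0$ for $s\geq R'\epsilon$. So the holonomy is $\omega$, and every weak limit of $J_f(\A_\epsilon)$ is a normal cycle supported in $K$. By the constancy theorem this limit is a real combination of the simplices $\tau$. The coefficient of $\tau$ is the integral of $J_f(\A_\epsilon)$ over a transverse disc. By Proposition \ref{prop:Charges} it equals $\sum\xi_\mu n_\mu(\tau)$. The proof of Theorem \ref{thm:Recovery} is complete.\qed

\medskip

For $a\in H^3(X;\Z)$, let $\Mass_{\min}(a)$ be the least mass of an integral cycle dual to $a$.

\begin{corollary}\label{cor:Infimum}
If $H^3(X;\Z)$ is torsion-free, then
\[
\lim_{\epsilon\ra 0}\ \inf_{\A\text{ on }P}\YM_\epsilon(\A)=\min_\mu\frac{1}{m_\mu}\Mass_{\min}(m_\mu c).
\]
\end{corollary}
\begin{proof}
By Theorems \ref{thm:Compactness} and \ref{thm:Recovery}, the limit is the minimum over $A^+$ of the affine function $\sum\omega_\mu\Mass_{\min}(m_\mu c)$. This is attained at a vertex.
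\end{proof}

\begin{remark*}
For $SU(N)$ and $Sp(N)$ all the labels equal $1$, and the limit is $\Mass_{\min}(c)$. For $E_8$ it is the minimum of $\Mass_{\min}(mc)/m$ over $1\leq m\leq 6$.
\end{remark*}

\section{Instantons}\label{sec:Instantons}

Let $\Omega$ be a closed $(n-3)$--form on $M$. Following \cite{Tian}, a connection is an \emph{$\Omega$--instanton} if $\ast F=-F\wedge\Omega$. Its energy is then $\int_Mc_2(\A)\wedge\Omega$. A \emph{calibration} on $X$ is a closed $(n-3)$--form $\psi$ of comass at most $1$. A cycle $Q$ is \emph{calibrated} if $Q(\psi)=\Mass(Q)$.

\subsection{Calibrated constituents}

\begin{theorem}\label{thm:Instantons}
Let $X$ be compact, possibly with boundary, and let $\psi$ be a calibration on $X$. Let $g_i$ be collapsing metrics on $M$, and let $\Omega_i$ be closed forms converging to $\pi^\ast\psi$ uniformly with respect to a fixed metric. Let $\A_i$ be $\Omega_i$--instantons on a fixed bundle $P\ra(M,g_i)$, or more generally connections with
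\begin{equation}\label{eq:Almost}
\YM_{g_i}(\A_i)-\int_Mc_2(\A_i)\wedge\Omega_i\ra 0 .
\end{equation}
If $\partial X\neq\emptyset$, assume that the $\A_i$ are bounded in $C^1$ on a neighbourhood of $\partial M$, with respect to a fixed metric and connection.

Then a subsequence has a holonomy $\omega$ and constituents $Q_\mu$. Each $Q_\mu$ is calibrated by $\psi$, and the energy densities converge weakly to $\sum\omega_\mu\|Q_\mu\|$.
\end{theorem}
\begin{proof}
Fix a connection $\A_0$ on $P$. The difference $c_2(\A_i)-c_2(\A_0)$ is the differential of a Chern--Simons form, which is bounded on $\partial M$. By Stokes' theorem, $|\int_Mc_2(\A_i)\wedge\eta|\leq C\|\eta\|_{C^0}$ for closed forms $\eta$. Hence the energy is bounded and
\[
\YM_{g_i}(\A_i)=\int_X\pi_\ast c_2(\A_i)\wedge\psi+o(1).
\]
Apply Theorem \ref{thm:Compactness} in the interior of $X$. Near $\partial X$ the forms $J_f(\A_i)$ are uniformly bounded. So the rectifiable currents $Q_\mu$ vanish there, and no mass of $J_f(\A_i)$ escapes to the boundary. The maps $h_i$ are equi-Lipschitz near $\partial X$, so they converge uniformly to $\omega$ there. Since $|\sigma_{f_\omega}|\leq C|h-\omega|$, the forms $\beta_{f_\omega}(\A_i)$ tend to zero on $\partial X$. By \eqref{eq:Def:J} and Stokes' theorem,
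\[
\lim\YM_{g_i}(\A_i)=\lim\int_XJ_{f_\omega}(\A_i)\wedge\psi=\sum\omega_\mu Q_\mu(\psi)\leq\sum\omega_\mu\Mass(Q_\mu).
\]
Theorem \ref{thm:Compactness}(2) gives the opposite inequality as an inequality of measures. So $Q_\mu(\psi)=\Mass(Q_\mu)$ for every $\mu\in I(\omega)$, and the limit measure is $\sum\omega_\mu\|Q_\mu\|$.
\end{proof}

\begin{example}
For $n=3$ and $\Omega_i=\psi=1$, instantons are anti-self-dual connections and calibrated cycles are effective. If $X$ is closed and $c_2(P)=k$, then $Q_\mu$ has degree $km_\mu$.

If $X$ is a Calabi--Yau $3$--fold with K\"ahler form $\kappa$, let $\psi$ be the real part of the holomorphic volume form and take $\Omega_\epsilon=\psi+\epsilon\,dt\wedge\kappa$ on $X\times S^1$. This gives $G_2$--instantons and special Lagrangian cycles. If $(X,\varphi)$ is a $G_2$--manifold, take $\psi=\ast\varphi$ and $\Omega_\epsilon=\psi+\epsilon\,dt\wedge\varphi$. This gives $\mathrm{Spin}(7)$--instantons and coassociative cycles.

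With boundary, the theorem applies to compact pieces of the collapsing manifolds with holonomy $G_2$ and $\mathrm{Spin}(7)$ constructed in \cite{FHN,Foscolo:Spin7}, when the base is smooth.
\end{example}

Theorem \ref{thm:Recovery} supplies a converse. We state it in the $\mathrm{Spin}(7)$ case, where $\pi_7F=0$ is the instanton equation.

\begin{corollary}
Let $X$ be a closed $G_2$--manifold with $H^3(X;\Z)$ torsion-free, let $P\ra X\times S^1$ be a $G$--bundle and put $c=\pi_\ast c_2(P)$. Given $\omega\in A^+$ and integral cycles $Q_\mu$, $\mu\in I(\omega)$, the following are equivalent.
\begin{enumerate}
\item There are $\epsilon_i\ra 0$ and connections $\A_i$ on $P$, with holonomy $\omega$ and constituents $Q_\mu$, such that $\|\pi_7F_{\A_i}\|_{L^2(g_{\epsilon_i})}\ra 0$.
\item Each $Q_\mu$ is coassociative and Poincar\'e dual to $m_\mu c$.
\end{enumerate}
\end{corollary}
\begin{proof}
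The left-hand side of \eqref{eq:Almost} equals $\frac{1}{2\pi^2}\|\pi_7F\|^2_{L^2}$. So (1) implies (2) by Theorems \ref{thm:Compactness} and \ref{thm:Instantons}. If (2) holds, the energies in Theorem \ref{thm:Recovery} tend to $\sum\omega_\mu m_\mu\int_Xc\wedge\psi=\int_Xc\wedge\psi$. This is also the limit of $\int_Mc_2(P)\wedge\Omega_{\epsilon_i}$, which gives (1).
\end{proof}

\subsection{The abelian background}

From now on $\omega\in\mathring{A}^+$. Given $a\in\Lie{h}$, choose a smooth function $u_a$ supported in $\mathring{A}^+$ and equal to $\langle a,\,\cdot\,\rangle$ near $\omega$, and extend it $\widehat{W}$--invariantly. Then $f_a=\nabla u_a$ is an adapted test field of level $0$, with weights $\langle a,\alpha_\mu^\vee\rangle$. Where $h\in\mathring{A}^+$, the form $dh$ is the mean of the Cartan component of $E$ in a gauge with $\Phi=h$. Therefore
\begin{equation}\label{eq:Gradient}
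\fint\langle\sigma_{f_a},E\rangle=d(u_a\circ h).
\end{equation}

\begin{prop}\label{prop:Dirac}
In Theorem \ref{thm:Instantons}, suppose that $X$ is closed, $g_i=g_{\epsilon_i}$ and $\Omega_i=\psi+\epsilon_i\,\theta\wedge\varphi$ for a form $\varphi$ on $X$. Suppose also that the $\A_i$ are instantons and $\omega\in\mathring{A}^+$. Let $\bar{h}_i$ be the mean of $h_i$. Then $\epsilon_i^{-1}(h_i-\bar{h}_i)$ converges in $L^1$ to the solution with mean zero of
\[
\Delta\Phi_\infty=-2\pi\sum_\mu\alpha_\mu^\vee\,\|Q_\mu\| .
\]
\end{prop}
\begin{proof}
The horizontal part of the instanton equation is $F_X\wedge\psi=\epsilon^{-1}\ast_XE$. By \eqref{eq:Gradient}, $\beta_{f_a}\wedge\psi=\frac{1}{2\pi\epsilon}\ast_Xd(u_a\circ h)$. Differentiating gives
\[
\epsilon_i^{-1}\Delta(u_a\circ h_i)\dv_g=-2\pi\,J_{f_a}(\A_i)\wedge\psi .
\]
The right-hand side is bounded in $L^1$. Since the $Q_\mu$ are calibrated, it converges weakly to $-2\pi\sum\langle a,\alpha_\mu^\vee\rangle\|Q_\mu\|$. The Green operator is compact from measures to $L^1$. So $\epsilon_i^{-1}u_a\circ h_i$, minus its mean, converges in $L^1$ to $\langle a,\Phi_\infty\rangle$. By Lemma \ref{lem:Holonomy}, $u_a\circ h_i-\langle a,h_i\rangle$ has $L^1$--norm $O(\epsilon_i^{n/(n-2)})=o(\epsilon_i)$.
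\end{proof}

For $n=3$, $\Phi_\infty$ has a pole $-\frac{1}{2r}\alpha_\mu^\vee$ at each constituent of type $\mu$. It is the analogue on $X$ of the singular background in \cite[\S 4]{FR}.

\subsection{A local theorem in dimension 4}

In dimension $4$ no global hypothesis is needed. The following result applies, for example, away from the singular fibres of the collapsing K3 surfaces of \cite{Foscolo:K3}.

\begin{theorem}\label{thm:Local}
Let $X$ be any connected oriented Riemannian $3$--manifold and let $g_i$ be collapsing metrics on $M$. Let $\A_i$ be anti-self-dual connections with locally bounded energy, holonomy $\omega\in\mathring{A}^+$ and constituents $Q_\mu$. Then every $Q_\mu$ is effective. Along a subsequence, the energy densities converge weakly to
\[
\sum_\mu\omega_\mu Q_\mu+\frac{1}{2\pi}|d\phi|^2\dv_g
\]
for a harmonic function $\phi\colon X\ra\Lie{h}$.
\end{theorem}
\begin{proof}
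Let $\bar{h}_i$ be the mean of $h_i$ on a fixed ball and put $\phi_i=\epsilon_i^{-1/2}(h_i-\bar{h}_i)$. By \eqref{eq:dh}, a subsequence converges to some $\phi$ weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Anti-self-duality for $g_i$ implies that $\epsilon_i^{1/2}F_X-\epsilon_i^{-1/2}\ast_XE\ra 0$ in $L^2_{\rm loc}$. Together with \eqref{eq:Gradient}, this shows that
\[
\epsilon_i^{1/2}\beta_{f_a}(\A_i)\rightharpoonup\frac{1}{2\pi}\ast_Xd\langle a,\phi\rangle\qquad\text{weakly in }L^2_{\rm loc}.
\]
The differential of the left-hand side is $\epsilon_i^{1/2}J_{f_a}(\A_i)$, which tends to zero. So $\phi$ is harmonic.

The energy density is $\pi_\ast c_2(\A_i)=J_{f_\omega}(\A_i)-d\beta_{f_\omega}(\A_i)$, and the first term converges to $\sum\omega_\mu Q_\mu$. Let $a$ run over an orthonormal basis of $\Lie{h}$. Where $h$ is near $\omega$ we have $-\sigma_{f_\omega}=\sum_a\langle a,h-\omega\rangle\sigma_{f_a}$. So by \eqref{eq:Bad:Set}, up to a term tending to zero in $L^1_{\rm loc}$,
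\[
-\beta_{f_\omega}=\sum_a\langle a,\bar{h}_i-\omega\rangle\,\beta_{f_a}+\sum_a\langle a,\phi_i\rangle\,\epsilon_i^{1/2}\beta_{f_a}.
\]
The differential of the first sum tends to zero, because $\bar{h}_i\ra\omega$ and $J_{f_a}$ is bounded in $L^1_{\rm loc}$. The second sum converges weakly to $\frac{1}{2\pi}\langle\phi,\ast_Xd\phi\rangle$, whose differential is $\frac{1}{2\pi}|d\phi|^2\dv_g$. This identifies the limit measure.

Write $Q_\mu=\sum_pn_\mu(p)\,\delta_p$. The atom of the limit measure at $p$ is $\sum\omega_\mu n_\mu(p)$. By Theorem \ref{thm:Compactness}(2) it is at least $\sum\omega_\mu|n_\mu(p)|$. Hence $n_\mu(p)\geq 0$ for all $\mu$ and $p$.
\end{proof}

\begin{remark*}
The harmonic term can occur. If $X$ is a ball and $dB=\ast_Xd\phi$, the abelian connections $\epsilon^{-1/2}B+(\omega+\epsilon^{1/2}\phi)\,dt$ are anti-self-dual and have energy density $\frac{1}{2\pi}|d\phi|^2$. Theorem \ref{thm:Instantons} shows that the term vanishes for a fixed bundle over a closed manifold.
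\end{remark*}

\end{document}
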